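\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\ol}{\overline}
\newenvironment{Proof}{\par\noindent{\bf Proof:}}{\hfill$\Box$\par\medskip}

\newtheorem{Defi}{Definition}[section]
\newtheorem{Rem}[Defi]{Remark}
\newtheorem{Lemma}[Defi]{Lemma}
\newtheorem{Cor}[Defi]{Corollary}
\newtheorem{Thm}[Defi]{Theorem}
\newtheorem{Prop}[Defi]{Proposition}

\begin{document}

\keywords{Teichm\"uller curve, origami, Veech group, faithful Galois action,
field of moduli}
\subjclass[2020]{14H30, 32G15, 11G32}

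\title{Galois actions on Teichm\"uller curves in every large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every geometrically connected finite \'etale covering of the
moduli stack of elliptic curves over a number field $K$ is realized by an
origami curve in $M_g$ with field of moduli $K$, for every sufficiently large
$g$. Hence $G_\QQ$ acts faithfully on the origami curves with a given Veech
group and with genus in a given set if and only if this set is infinite.
\newline
We also prove that the action is faithful on non-arithmetic Teichm\"uller
curves, and on the origami curves in any infinite family of strata with zeros
of bounded order.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a compact Riemann surface of genus $g\geq 2$ and $\omega\neq 0$ a
holomorphic one-form on $X$. The linear parts of the orientation-preserving
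affine diffeomorphisms of $(X,\omega)$ form its {\em Veech group}. If this
group is a lattice, then $(X,\omega)$ is a {\em Veech surface} and its
Teichm\"uller disc projects to an algebraic curve $C\subset M_g$, a
{\em Teichm\"uller curve}. The basic examples are {\em origamis}, the
coverings of an elliptic curve branched over one point. The absolute Galois
group $G_\QQ$ permutes the Teichm\"uller curves in $M_g$. The fixed field of
the stabilizer of $C$ is its {\em field of moduli} $\QQ(C)$.

M\"oller proved that each $\sigma\neq 1$ in $G_\QQ$ moves an origami curve
isomorphic to $\PP^*=\PP^1\smallsetminus\{0,1,\infty\}$ in some moduli space
$M_{g,[n]}$ (\cite{Mo05} Thm.~5.4). Nisbach \cite{Ni14} reproved and refined
this. Ellenberg and McReynolds \cite{ElMc12} realized every subgroup of finite
index in $\Gamma(2)$ containing $-1$ as a Veech group. They deduced that every
curve over $\ol\QQ$ is birational over $\CC$ to a Teichm\"uller curve in some
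$M_g$. Most congruence groups had been realized by Schmith\"usen \cite{Sc05}.
For the analogous questions on single curves with many automorphisms see
\cite{GoJa15}, \cite{Ku14} and \cite{Bu26}.

In these results the genus is an outcome of the construction. We show that the
Veech group, the field of moduli and the genus can be prescribed together,
provided that the genus is large.

\medskip\noindent
{\bf Theorem \ref{main}} {\it Let $K\subset\ol\QQ$ be a number field and let
$\cD\to\cM_{1,1}\otimes K$ be a geometrically connected finite \'etale
covering, which corresponds over $\CC$ to $\Gamma\subset\SL_2(\ZZ)$. For every
sufficiently large $g$ there is an origami of genus $g$ with Veech group
$\Gamma$ whose Teichm\"uller curve $C\subset M_g$ has field of moduli $K$. The
normalization of $C$ is isomorphic over $K$ to the coarse space of $\cD$.}

\medskip\noindent
{\bf Corollary \ref{faithful}} {\it Let $\Gamma\subset\SL_2(\ZZ)$ have finite
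index. Each $\sigma\neq1$ in $G_\QQ$ moves an origami curve with Veech group
$\Gamma$ in $M_g$ for all but finitely many $g$. The action of $G_\QQ$ on the
origami curves with Veech group $\Gamma$ in $\bigsqcup_{g\in S}M_g$ is
faithful if and only if the set $S\subset\ZZ_{\geq2}$ is infinite.}

\medskip
The case $\Gamma=\Gamma(2)$ contains M\"oller's theorem. The theorem of
Ellenberg and McReynolds on birational models also holds in every large genus,
and over the given ground field (Cor.~\ref{birational}).

Faithfulness is not special to origamis. The field of moduli of any
Teichm\"uller curve can be enlarged at will by an unramified covering that
keeps the Veech group (Thm.~\ref{unram}). If the Veech group may shrink, we
again reach all large genera, and we can prescribe the orders of the zeros.

\medskip\noindent
{\bf Theorem \ref{strata}} {\it Let $K$ be a number field.
\newline
{\rm i)} Let $(X_0,\omega_0)$ be a Veech surface. For every sufficiently large
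$g$ some covering of $(X_0,\omega_0)$ generates a Teichm\"uller curve
$C\subset M_g$ with $\QQ(C)\supset K$.
\newline
{\rm ii)} Let $k\geq1$. All but finitely many strata of one-forms with zeros
of order at most $k$ contain an origami whose curve $C$ satisfies
$\QQ(C)\supset K$.}

\medskip
The origamis in Theorem \ref{main} are fibre products, as in \cite{Mo05}. The
first factor carries the arithmetic. It is built from known injectivity
theorems for the universal monodromy, and in such a way that its degree and
its Euler characteristic are coprime. The second factor is a cyclic covering
branched over torsion points. It leaves the arithmetic unchanged, and because
of the coprimality it can adjust the genus to any large value.

We do not decide whether $G_\QQ$ can act faithfully on {\em all} origami
curves of one fixed genus, with no restriction on the Veech group.

\section{Origami curves and their fields of moduli}\label{prelim}

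Veech surfaces have genus at least two in this paper, and coverings are
connected. We write $C(X,\omega)\subset M_g$ for the Teichm\"uller curve of
$(X,\omega)$. Its normalization is the quotient of $\HH$ by the Veech group.
Elements of $G_\QQ$ are extended to automorphisms of $\CC$ when necessary. We
use two standard facts.

\begin{itemize}
\item[(T1)] $C(X,\omega)=C(X',\omega')$ if and only if
$(X',\omega')\in\GL_2^+(\RR)\cdot(X,\omega)$. This follows from
Teichm\"uller's uniqueness theorem.
\item[(T2)] $C(X,\omega)$ is defined over $\ol\QQ$, and
$(X^\sigma,\omega^\sigma)$ is a Veech surface with Teichm\"uller curve
$C(X,\omega)^\sigma$. See \cite{Mo05} \S3 for origamis and \cite{Mo06a} \S5 in
general.
\end{itemize}

An {\em origami covering} is a covering $\pi:X\to E=\CC/\Lambda$ unramified
outside the origin $O$. We give $X$ the form $\omega=\pi^*dz$ and write its
Veech group in an oriented basis of $\Lambda$.

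\begin{Defi}
An origami covering of genus at least two is {\em reduced} if the periods of
$\omega$ relative to its zeros generate $\Lambda$.
\end{Defi}

Equivalently, $\pi$ is not the composite of an origami covering and an isogeny
of degree greater than one. So the notion is Galois invariant. A reduced
covering is recovered from $(X,\omega)$ by integrating $\omega$ from one of
its zeros.

Let $\cM_{h,n}$ be the moduli stack over $\QQ$ of curves of genus $h$ with $n$
punctures, where $2h-2+n>0$. Its \'etale fundamental group surjects onto
$G_\QQ$ and has an outer action on the profinite fundamental group $\Pi_{h,n}$
of a geometric fibre. We cite the following.

\begin{Thm}\label{cited}
{\rm i) (\cite{MaTa00} for $n>0$, \cite{HoMo11} Cor.~6.4 in general)} The
kernel of $\pi_1(\cM_{h,n})\to\Out(\Pi_{h,n})$ has trivial image in $G_\QQ$.
\newline
{\rm ii) (\cite{As01})} The map
$\pi_1(\cM_{1,1}\otimes\ol\QQ)=\widehat{\SL_2(\ZZ)}\to\Out(\Pi_{1,1})$ is
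injective.
\end{Thm}

Put $P=\pi_1(\cM_{1,1})$. The two statements together show that $P$ embeds in
$\Out(\Pi_{1,1})$. As base point we fix from now on the curve
$$E:\ y^2=x^3+sx+t \quad\text{over}\quad F=\QQ(s,t)\subset\CC,$$
with $s,t$ algebraically independent. The space of such Weierstra\ss\
equations is a $\mathbb G_m$-torsor over $\cM_{1,1}$, so $G_F\to P$ is
surjective. Isomorphism classes of origami coverings of $E_{\ol F}$ correspond
to conjugacy classes of open subgroups of $\Pi_{1,1}$. The action of $G_F$ on
them by conjugation factors through $P$. We write $P(\pi)$ for the stabilizer
of the class of $\pi$. It is open in $P$.

\begin{Prop}\label{dictionary}
Let $\pi:X\to E$ be a reduced origami covering and $C=C(X,\omega)$. The Veech
group is $P(\pi)\cap\SL_2(\ZZ)$, and $\QQ(C)$ is the fixed field of the image
of $P(\pi)$ in $G_\QQ$. Over this field the normalization of $C$ is the coarse
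space of the covering of $\cM_{1,1}$ defined by $P(\pi)$.
\end{Prop}

\begin{Proof}
The reduced origami coverings of $E$ of given degree and genus form a finite
$P$-set. The corresponding covering of $\cM_{1,1}$ has as coarse space the
Hurwitz space of these origamis, which maps to $M_g$ over $\QQ$. Its geometric
components correspond to the $\SL_2(\ZZ)$-orbits. The component through $\pi$
is the quotient of $\HH$ by $P(\pi)\cap\SL_2(\ZZ)$, and it maps onto $C$
(\cite{Mo05} \S3). Its stabilizer in $G_\QQ$ is the image of $P(\pi)$.

Since $\pi$ is recovered from $(X,\omega)$, every affine diffeomorphism of $X$
descends to $(E,O)$. Hence $P(\pi)\cap\SL_2(\ZZ)$ is the whole Veech group,
and the component is the normalization of $C$. For the same reason and by
(T1), distinct components have distinct images in $M_g$. So $C$ and the
component have the same stabilizer in $G_\QQ$.
\end{Proof}

\section{Subgroups with prescribed stabilizer}\label{groups}

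In this section $\Pi$ is either $\Pi_{1,1}$ or $\Pi_{h,0}$ with $h\geq2$. For
an open subgroup $M$ let $M(n)$ be the kernel of
$M\to M^{\rm ab}\otimes\ZZ/n\ZZ$. It is open and characteristic in $M$. The
formulas of Gasch\"utz and Chevalley--Weil imply:

\begin{itemize}
\item[(R)] If $M\lhd M'$ are open in $\Pi$ and the prime $p$ does not divide
$[M':M]$, then the $\FF_p[M'/M]$-module $M/M(p)$ and its dual contain the
regular representation.
\end{itemize}

If $\Pi=\Pi_{1,1}$, let $c$ be a loop around the puncture. The {\em inertia
groups} of $M$ are the intersections of $M$ with the conjugates of
$\ol{\langle c\rangle}$.

We fix a closed subgroup $A\subset\Aut(\Pi)$ and an open subgroup $B\subset A$
containing the inner automorphisms. If $\Pi=\Pi_{1,1}$, we assume that $A$
permutes the inertia groups. The idea of detecting automorphisms by means of
(R) goes back to Jarden \cite{Ja80}; see also \cite{GoJa15}. Distinct primes
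serve as labels, as in \cite{ElMc12}.

\begin{Lemma}\label{small}
There are an open characteristic subgroup $M\subset\Pi$ and an open subgroup
$H\lhd M$ with $M/H$ cyclic, such that every $\alpha\in A$ with $\alpha(H)=H$
lies in $B$. If $\Pi=\Pi_{1,1}$, we may assume that $H$ contains no inertia
group of $M$.
\end{Lemma}

\begin{Proof}
As $B$ is open, there is an open characteristic subgroup $M_0\subset\Pi$ such
that the elements of $A$ acting trivially on $\Pi/M_0$ lie in $B$. Choose a
prime $p\nmid[\Pi:M_0]$ and put $M=M_0(p)$ and $V_0=M_0/M$. By (R) the group
$\Pi/M_0$ acts faithfully on $V_0$.

Let $N_1,\dots,N_r\subset M_0$ be the preimages of the hyperplanes of $V_0$.
Choose distinct odd primes $p_0,\dots,p_r$ different from $p$. The regular
representation of $V_0$ contains a non-zero vector with stabilizer $N_i/M$,
namely the sum of the elements of this subgroup. So by (R) there are
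surjections $\psi_i:M\to\FF_{p_i}$, $1\leq i\leq r$, such that the stabilizer
of $\psi_i$ under conjugation by $M_0$ is $N_i$.

If $\Pi=\Pi_{1,1}$, we choose one more homomorphism. The curve defined by
$M\subset\Pi(p)$ has at least two punctures. We can therefore assign to its
punctures non-zero elements of $\FF_{p_0}$ with sum zero. This gives
$\psi_0:M\to\FF_{p_0}$ which is non-trivial on every inertia group.

Let $H$ be the intersection of the kernels of all the $\psi_i$. Then $M/H$ is
cyclic. Suppose that $\alpha(H)=H$. Then $\alpha$ preserves each $\ker\psi_i$,
hence multiplies $\psi_i$ by a scalar. For $i\geq1$ it therefore preserves the
stabilizer $N_i$. So $\alpha$ fixes every hyperplane of $V_0$ and acts on
$V_0$ as a scalar. It follows that $x$ and $\alpha(x)$ act in the same way on
$V_0$ for all $x\in\Pi$. Thus $\alpha$ is trivial on $\Pi/M_0$ and lies in
$B$.
\end{Proof}

Put $M_1=M([M:H])$ and $Q=\Pi/M_1$.

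\begin{Prop}\label{stabilizer}
For every prime $q\nmid|Q|$ there is an open normal subgroup $N$ of $\Pi$ with
$M_1(q)\subset N\subsetneq M_1$ whose stabilizer in $A$ is $B$. If
$\Pi=\Pi_{1,1}$, we may assume that $c$ fixes no non-zero vector of $V=M_1/N$.
\end{Prop}

\begin{Proof}
The space $W=M_1/M_1(q)$ is a semisimple module over the abelian group
$M/M_1$. For $M_1\subset H'\subset M$ with $M/H'$ cyclic, let $W[H']$ be the
sum of the simple submodules on which $M$ acts with kernel $H'$. Then
$$W=\bigoplus_{H'}W[H'],\qquad \alpha(W[H'])=W[\alpha(H')]\quad(\alpha\in A),$$
and every summand is non-zero by (R). Let $N\subset M_1$ be the preimage of
the sum of those $W[H']$ for which $H'$ is not in the orbit $B\cdot H$. It is
invariant under $B$, and in particular normal. If $\alpha(N)=N$, then
$\alpha(H)=\beta(H)$ for some $\beta\in B$, and Lemma \ref{small} gives
$\alpha\in B$.

Let $\Pi=\Pi_{1,1}$ and let $c^j$ generate $\ol{\langle c\rangle}\cap M$.
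Since $B$ permutes the inertia groups, $c^j$ lies in no $H'\in B\cdot H$. Its
fixed space in a simple submodule of such a $W[H']$ is a proper submodule,
hence zero. As $V$ is the sum of these $W[H']$, neither $c^j$ nor $c$ fixes a
non-zero vector of $V$.
\end{Proof}

\section{Two kinds of coverings}

\subsection{Affine coverings}
For the normal covering defined by $N$, the degree and the Euler
characteristic have a large common factor. We pass to an intermediate covering
for which they are coprime.

\begin{Prop}\label{seed}
For every open subgroup $U\subset P$ there is an origami covering
$\rho:Y\to E$ with the following properties, where $d=\deg\rho$ and
$\gamma=g(Y)-1$.
\begin{itemize}
\item[i)] $P(\rho)=U$.
\item[ii)] $\rho$ does not factor through an isogeny of degree greater than
one, and $\rho^{-1}(O)$ contains both ramified and unramified points.
\item[iii)] $d$ is a power of a prime $q>7$ which does not divide $\gamma$.
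Moreover $d\equiv1$ and $\gamma\equiv0$ modulo $3$.
\end{itemize}
\end{Prop}

\begin{Proof}
By Theorem \ref{cited} we may regard $P$ as a closed subgroup of $\Out(\Pi)$,
where $\Pi=\Pi_{1,1}$. Let $A$ and $B$ be the preimages of $P$ and $U$ in
$\Aut(\Pi)$. Apply Prop.~\ref{stabilizer} with a prime $q>7$ such that
$q\equiv1\bmod 3|Q|$. By the Schur--Zassenhaus theorem the extension
$$1\to V\to\Pi/N\to Q\to1$$
splits, and all complements are conjugate. Let $\Delta\subset\Pi$ be the
preimage of a complement and $\rho$ the corresponding covering. Its degree is
$d=|V|$. The conjugacy class of $\Delta$ and the group $N=\Delta\cap M_1$
determine each other. This proves i).

The monodromy action on $\Pi/\Delta\cong V$ is by affine maps. The linear part
of $c$ does not have the eigenvalue $1$. So $c$ has exactly one fixed point,
which proves the second half of ii). The intermediate coverings have fibres
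$V/V'$ for the submodules $V'\subset V$. On these, too, $c$ has exactly one
fixed point, whereas it acts trivially on the fibre of an isogeny. This proves
the first half.

Take the fixed point as origin, so that $c$ acts linearly. Its order $e>1$ on
$V$ divides $|Q|$. The number $\nu=|\rho^{-1}(O)|$ of its cycles satisfies
$$e\nu=\sum_{i=0}^{e-1}|\ker(c^i-1)|.$$
Each term is a power of $q$, the term with $i=1$ equals $1$, and there are
$e<q$ terms. Hence $q\nmid\nu$. Each term is also congruent to $1$ modulo
$3e$, so $\nu\equiv1\bmod3$. Now iii) follows from the Riemann--Hurwitz
formula $2\gamma=d-\nu$.
\end{Proof}

\subsection{Cyclic coverings}
Ramification over torsion points was used in \cite{Sc05} to control Veech
groups. We use it to control the genus. Let $T_n\subset E$ be the set of
points of exact order $n$, and
$$J(n)=|T_n|=n^2\prod_{p\mid n}(1-p^{-2}).$$
Then $J(2)=3$, $J(3)=8$ and $J(5)=24$. Furthermore
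$$J(6\cdot2^i)=24\cdot2^{2i},\qquad J(8\cdot2^i)=24\cdot2^{2i+1}
\qquad(i\geq0).\eqno(1)$$

Let $k>1$ be odd and let $a_n$, $n\geq2$, be integers, almost all zero, with
$$\gcd(a_2,k)=1,\qquad \sum_n a_nJ(n)\equiv0\bmod k.\eqno(2)$$
The points of $T_n$ add up to $O$. So there is a function $\varphi$ on $E$
with divisor $\sum_n a_n(T_n-J(n)\,O)$. We call the covering $Z\to E$ given by
$w^k=\varphi$ a {\em torsion covering} of degree $k$. It is totally ramified
over $T_2$ and unramified over $O$. With $\delta_n=\gcd(a_n,k)$, all
ramification indices over $T_n$ equal $k/\delta_n$, and
$$g(Z)-1=\sum_{n\geq2}J(n)\,\frac{k-\delta_n}{2}.\eqno(3)$$
The divisor of $\varphi$ is defined over $F$, so $Z^\tau\cong Z$ over $E$ for
all $\tau\in G_F$.

\begin{Lemma}\label{cyclic}
Let $k=2u+1$ be a positive multiple of $35$ which is prime to $3$, and let
$\delta\in\{1,5\}$. Every sufficiently large integer
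$$z\equiv 3u+4(k-\delta)\bmod24$$
equals $g(Z)-1$ for a torsion covering $Z$ of degree $k$.
\end{Lemma}

\begin{Proof}
We first choose the $\delta_n$. Put $\delta_2=\delta_5=1$ and
$\delta_3=\delta$. These three terms contribute $3u+4(k-\delta)+24u$ to (3).
What remains of $z$ has the form $24R$ with $R$ a large integer.

Since $5\nmid24u$, Dirichlet's theorem lets us fix, independently of $z$, a
set of $2u$ primes $n>5$ with $n\equiv5\bmod24u$. They satisfy
$$J(n)/24=(n^2-1)/24\equiv1\bmod u.$$
Choose $1\leq x,y\leq u$ with $-2x-3y\equiv R\bmod u$. Put $\delta_n=5$ for
$x$ of these primes and $\delta_n=7$ for $y$ others. We have $(k-5)/2=u-2$ and
$(k-7)/2=u-3$. So these terms contribute $24R'$, where $R'\equiv R\bmod u$ and
$R'$ is bounded independently of $z$.

For large $z$ the integer $(R-R')/u$ is positive. By (1), its binary expansion
writes it as a sum of $J(n)/24$ over distinct numbers $n$ of the form
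$6\cdot2^i$ or $8\cdot2^i$. Put $\delta_n=1$ for these $n$, and $\delta_n=k$
for all $n$ not yet mentioned. Now the right hand side of (3) equals $z$.

For $n\neq2,5$ put $a_n=\delta_n$ if $\delta_n\neq k$, and $a_n=0$ otherwise.
Every residue modulo the odd number $k$ is a sum of two units, and $3$ and
$24$ are units. So we can choose $a_2$ and $a_5$ prime to $k$ such that
$3a_2+24a_5$ has any given residue. In particular we can satisfy (2).
\end{Proof}

\section{Origami curves in every large genus}

Let $\rho:Y\to E$ be as in Prop.~\ref{seed} and let $Z$ be a torsion covering
of degree $k$. Their branch loci are disjoint, so $X=Y\times_EZ$ is smooth.
Let $f:X\to E$ be the projection. Let $L$ be the least common multiple of the
$n$ with $\delta_n\neq k$, and put $\pi=[L]\circ f$.

\begin{Lemma}\label{product}
The map $\pi$ is a reduced origami covering with $P(\pi)=U$, and
$$g(X)-1=k\gamma+d\,(g(Z)-1).$$
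\end{Lemma}

\begin{Proof}
The map $X\to Y$ is totally ramified over $\rho^{-1}(T_2)$. Hence $X$ is
connected, and the Riemann--Hurwitz formula for this map gives the genus. It
also follows that $X\to Y$ is surjective on fundamental groups. So is
$Y\to E$, by Prop.~\ref{seed}~ii). Thus the absolute periods of $f^*dz$ form
the whole lattice $\Lambda$. The branch points of $f$ are $O$ and the points
of the $T_n$ with $\delta_n\neq k$, and they generate $E[L]$. Hence the
relative periods of $f^*dz$ generate $L^{-1}\Lambda$, and $\pi$ is a reduced
origami covering.

Let $\tau\in G_F$. If $\rho^\tau\cong\rho$, then $\pi^\tau\cong\pi$ because
$Z^\tau\cong Z$. Conversely let $\phi:X^\tau\to X$ be an isomorphism with
$\pi\circ\phi=\pi^\tau$. Then $f\circ\phi-f^\tau$ takes values in $E[L]$ and
is therefore constant. For both $f$ and $f^\tau$, the origin is the only point
of $E$ over which two different ramification indices occur. So the constant is
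zero and $\phi$ is an isomorphism from $f^\tau$ to $f$.

Finally, $Y$ is the largest intermediate covering of $f$ which is unramified
outside $O$. Indeed, a larger one would be both unramified and totally
ramified over the points $\rho^{-1}(T_2)$ of $Y$. The same holds for $Y^\tau$.
Hence $\phi$ induces an isomorphism $\rho^\tau\cong\rho$.
\end{Proof}

\begin{Thm}\label{main}
Let $K\subset\ol\QQ$ be a number field and let $\cD\to\cM_{1,1}\otimes K$ be a
geometrically connected finite \'etale covering, which corresponds over $\CC$
to $\Gamma\subset\SL_2(\ZZ)$. For every sufficiently large $g$ there is an
origami of genus $g$ with Veech group $\Gamma$ whose Teichm\"uller curve
$C\subset M_g$ has field of moduli $K$. The normalization of $C$ is isomorphic
over $K$ to the coarse space of $\cD$.
\end{Thm}

\begin{Proof}
The covering $\cD$ is defined by an open subgroup $U\subset P$ with image
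$G_K$ in $G_\QQ$ and with $U\cap\SL_2(\ZZ)=\Gamma$. Take $\rho$, $d$ and
$\gamma$ from Prop.~\ref{seed}. We claim that for each residue $r$ modulo
$24d$ there are $k=2u+1$ and $\delta$ as in Lemma \ref{cyclic} with
$$k\gamma+d\,\bigl(3u+4(k-\delta)\bigr)\equiv r\bmod 24d.\eqno(4)$$
\begin{itemize}
\item Modulo $d$ the condition is $k\gamma\equiv r$. As $\gamma$ is prime to
$d$, it is solved by a class of $k$ modulo $d$.
\item Modulo $8$ it is $\gamma+u(2\gamma+3d)\equiv r$. As $2\gamma+3d$ is odd,
it is solved by a class of $u$ modulo $8$, that is, by an odd class of $k$
modulo $16$.
\item Modulo $3$ it is $k-\delta\equiv r$. Choose $\delta\in\{1,5\}$ with
$r+\delta\not\equiv0$. Then it is solved by a non-zero class of $k$ modulo
$3$.
\end{itemize}
The moduli $d$, $16$, $3$ and $35$ are pairwise coprime, so the claim follows.
Fix such a pair $(k,\delta)$ for each of the finitely many $r$.

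Let $g$ be large and take the pair that belongs to the residue of $g-1$. By
(4), the number $z=(g-1-k\gamma)/d$ is a large integer congruent to
$3u+4(k-\delta)$ modulo $24$. Lemma \ref{cyclic} gives a torsion covering of
degree $k$ and genus $z+1$. Lemma \ref{product} then gives a reduced origami
covering $\pi$ of genus $g$ with $P(\pi)=U$. We conclude by
Prop.~\ref{dictionary}.
\end{Proof}

\begin{Cor}\label{faithful}
Let $\Gamma\subset\SL_2(\ZZ)$ have finite index. Each $\sigma\neq1$ in $G_\QQ$
moves an origami curve with Veech group $\Gamma$ in $M_g$ for all but finitely
many $g$. The action of $G_\QQ$ on the origami curves with Veech group
$\Gamma$ in $\bigsqcup_{g\in S}M_g$ is faithful if and only if the set
$S\subset\ZZ_{\geq2}$ is infinite.
\end{Cor}

\begin{Proof}
The covering of $\cM_{1,1}\otimes\ol\QQ$ defined by $\Gamma$ has a model over
a number field $K$. After enlarging $K$ we may assume that $\sigma\notin G_K$.
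Theorem \ref{main} gives the first statement, and with it faithfulness for
infinite $S$.

A stratum contains only finitely many affine equivalence classes of Veech
surfaces whose Veech group has covolume below a given bound (\cite{SmWe10}
Cor.~1.4). So for finite $S$ the set of curves in question is finite, and the
action is not faithful.
\end{Proof}

\begin{Cor}\label{birational}
Let $D$ be a smooth geometrically connected curve over a number field $K$. For
every sufficiently large $g$ there is an origami curve in $M_g$ with field of
moduli $K$ which is birational to $D$ over $K$.
\end{Cor}

\begin{Proof}
By Belyi's theorem \cite{Be79}, a dense open subset of the projective model of
$D$ is a finite \'etale covering of $\PP^*$ over $K$. The stack of elliptic
curves with full level two structure is finite \'etale over $\cM_{1,1}$ and
has coarse space $\PP^*$. Pull the covering back to this stack and apply
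Theorem \ref{main}.
\end{Proof}

\begin{Rem}{\rm
By Prop.~\ref{dictionary}, every origami curve gives rise to a pair $(K,\cD)$
as in Theorem \ref{main}, so the theorem realizes all possible pairs. By the
finiteness theorem of \cite{SmWe10} quoted above, the lower bound on $g$
cannot be chosen independently of $K$, even for fixed $\Gamma$.}
\end{Rem}

\section{Non-arithmetic Teichm\"uller curves and strata}

We now apply section \ref{groups} to closed surfaces. Let $N$ be an open
normal subgroup of $\Pi_{h,0}$ which is invariant under the mapping class
group. It defines an unramified covering $X_N\to X$ of every curve $X$ of
genus $h$. The Sylow argument in the next proof is adapted from \cite{ElMc12}
Prop.~4.1.

\begin{Lemma}\label{closed}
Let $h\geq2$ and let $K$ be a number field. There is such a subgroup $N$ with
the following properties, for all curves $X$, $X'$ of genus $h$ and all
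$\sigma\in G_\QQ$.
\begin{itemize}
\item[i)] The coverings $(X_N)^\sigma$ and $(X^\sigma)_N$ of $X^\sigma$ are
isomorphic if and only if $\sigma\in G_K$.
\item[ii)] Every isomorphism of curves $(X_N)^\sigma\to X'_N$ descends to an
isomorphism $X^\sigma\to X'$.
\end{itemize}
\end{Lemma}

\begin{Proof}
Let $\Pi=\Pi_{h,0}$. Let $A$ and $B$ be the preimages in $\Aut(\Pi)$ of the
images of $\pi_1(\cM_{h,0})$ and $\pi_1(\cM_{h,0}\otimes K)$ in $\Out(\Pi)$.
Prop.~\ref{stabilizer} gives an open normal subgroup $N_0$ with stabilizer
$B$. By Theorem \ref{cited}~i), its stabilizer in $\pi_1(\cM_{h,0})$ is
exactly $\pi_1(\cM_{h,0}\otimes K)$.

Choose a prime $r>84(h-1)$ which does not divide $[\Pi:N_0]$, and put
$N=N_0\cap\Pi(r)$. Then
$$G:=\Pi/N=\Pi/N_0\times R,\qquad R=N_0/N\cong(\ZZ/r\ZZ)^{2h}.$$
As $R$ is the only Sylow $r$-subgroup of $G$, the groups $N$ and $N_0$ have
the same stabilizer. So $N$ is invariant under the mapping class group, and
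its orbit defines the covering $\cM_{h,0}\otimes K\to\cM_{h,0}$. The coverings
$X_N\to X$ form the geometric component with stabilizer $G_K$. This proves i).

For ii) let $G$ act freely on a curve $Y$ with quotient of genus $h$. It
suffices to characterize $G$ inside $\Aut(Y)$. By Hurwitz's bound,
$[\Aut(Y):G]\leq84(h-1)<r$. So $R$ is a Sylow subgroup of $\Aut(Y)$ with fewer
than $r$ conjugates, and therefore the only one. Its centralizer $G'$ contains
$G$ and splits as $G'=R\times G''$. Since $R$ acts freely, the stabilizers in
$G'$ of the points of $Y$ lie in $G''$. Thus $Y/G''\to Y/G'$ is unramified
with group $R$, and $Y/G'$ has genus at least $h$. It is covered by $Y/G$,
which has genus $h\geq2$. Hence $G=G'$ is the centralizer of the unique Sylow
$r$-subgroup of $\Aut(Y)$.
\end{Proof}

\begin{Thm}\label{unram}
Let $(X,\omega)$ be a Veech surface with Teichm\"uller curve $C$ and let $K$
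be a number field. There is an unramified normal covering of $(X,\omega)$ with
the same Veech group whose Teichm\"uller curve has field of moduli
$K\cdot\QQ(C)$. In particular $G_\QQ$ acts faithfully on the Teichm\"uller
curves with this Veech group.
\end{Thm}

\begin{Proof}
Take $X_N$ from Lemma \ref{closed}, with the pullback of $\omega$. A matrix
$\theta\in\SL_2(\RR)$ lies in the Veech group of $X$ if and only if
$\theta\cdot X\cong X$ as translation surfaces. We have
$\theta\cdot X_N=(\theta\cdot X)_N$. Isomorphisms $\theta\cdot X\to X$ lift,
because $N$ is invariant, and isomorphisms $\theta\cdot X_N\to X_N$ descend by
ii). So the Veech groups agree.

The Teichm\"uller curve of $X_N$ consists of the curves $X'_N$ with $X'\in C$.
By i) and ii) it is fixed by $\sigma$ if and only if $\sigma\in G_K$ and
$C^\sigma=C$.
\end{Proof}

Every Veech surface $(Y,\eta)$ has a {\em minimal quotient}
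$Y\to Y_{\min}$. If $(Y,\eta)$ covers a torus, this is the map to $\CC$ modulo
the absolute periods. Otherwise it is the translation covering which factors
through every translation covering $Y\to Y'$ (\cite{Mo06b} Thm.~2.6). We call
a point of $Y$ {\em special} if it is a zero of $\eta$ or if $Y$ is an origami
and the point lies over a torsion point. Coverings of $Y$ branched only over
special points are again Veech surfaces, and they are origamis if $Y$ is one
(see \cite{GuJu00}).

\begin{Lemma}\label{prime}
Let $(Y,\eta)$ be a Veech surface and let $m>\deg(Y\to Y_{\min})$ be a prime.
Let $y_1,\dots,y_l$, $l\geq1$, be distinct special points and let
$1\leq b_i<m$ be integers with even sum. There is a covering
$(X,\omega)\to(Y,\eta)$ of degree $m$ with one ramification point of index
$b_i+1$ over each $y_i$ and no other ramification. It satisfies
$\QQ(C(X,\omega))\supset\QQ(C(Y,\eta))$.
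\end{Lemma}

\begin{Proof}
Choose cycles of lengths $b_i+1$ in $S_m$ as local monodromies. The inverse of
their product is even, hence a commutator in $S_m$ (\cite{Or51}). Assign its
two entries to one handle of $Y$, an $m$-cycle and the identity to a second
handle, and the identity to all remaining generators. This transitive
representation defines $X$.

Put $d=\deg(Y\to Y_{\min})$ and suppose that $\sigma$ fixes $C(X,\omega)$. By
(T1) and (T2) there is $\theta\in\GL_2^+(\RR)$ with
$X^\sigma\cong\theta\cdot X$ as translation surfaces. This surface covers both
$\theta\cdot Y$ and $Y^\sigma$ with degree $m$. Both coverings are ramified
and of prime degree, so they do not change the absolute periods. In either
case of the definition, $\theta\cdot Y$ and $Y^\sigma$ therefore lie between
$\theta\cdot X$ and its minimal quotient $\theta\cdot Y_{\min}$. Both have
degree $d$ over the latter.

The compositum of their function fields has degree at most $d<m$ over each of
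them, and this degree divides $m$. So it is $1$, and
$Y^\sigma\cong\theta\cdot Y$ as translation surfaces. Thus $\sigma$ fixes
$C(Y,\eta)$.
\end{Proof}

\begin{Thm}\label{strata}
Let $K$ be a number field.
\newline
{\rm i)} Let $(X_0,\omega_0)$ be a Veech surface. For every sufficiently large
$g$ some covering of $(X_0,\omega_0)$ generates a Teichm\"uller curve
$C\subset M_g$ with $\QQ(C)\supset K$.
\newline
{\rm ii)} Let $k\geq1$. All but finitely many strata of one-forms with zeros
of order at most $k$ contain an origami whose curve $C$ satisfies
$\QQ(C)\supset K$.
\end{Thm}

\begin{Proof}
i) Let $Y$ be the covering of $X_0$ given by Theorem \ref{unram} and put
$v=2g(Y)-2$. For large $g$ the prime number theorem gives a prime
$m>\deg(Y\to Y_{\min})$ with
$$\frac{2g-1}{v+1}\leq m<\frac{2g-2}{v}.$$
Then $b_1=2g-2-mv$ is even and $1\leq b_1<m$. Apply Lemma \ref{prime} with
$l=1$ and with $y_1$ a zero. The resulting surface has genus $g$.

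ii) For $1\leq j\leq k$ take an origami with exactly two zeros, both of order
$j$. A cyclic covering of degree $j+1$ of a torus, totally ramified over two
torsion points and unramified elsewhere, will do. Theorem \ref{unram} turns it
into an origami $Y_j$ whose curve has a field of moduli containing $K$. All
zeros of $Y_j$ have order $j$; let $v_j$ be their number. Fix a prime $m$
larger than $k$ and than all the degrees $\deg(Y_j\to(Y_j)_{\min})$.

With finitely many exceptions, a stratum with zeros of order at most $k$ has
more than $mv_j$ zeros of order $j$ for some $j$. Remove $mv_j$ of these and
let $b_1,\dots,b_l$ be the remaining orders. Their sum is
$2g-2-m(2g(Y_j)-2)$, which is even. Apply Lemma \ref{prime} to $Y_j$ and to
$l$ special points which are not zeros. The resulting origami lies in the
given stratum.
\end{Proof}

In particular, each $\sigma\neq1$ moves a non-arithmetic Teichm\"uller curve
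and an origami curve of the principal stratum in every sufficiently large
genus.

\begin{thebibliography}{HoMo11}

\bibitem[As01]{As01} M.~Asada, {\em The faithfulness of the monodromy
representations associated with certain families of algebraic curves},
J. Pure Appl. Algebra 159 (2001), 123--147.

\bibitem[Be79]{Be79} G.~V.~Belyi, {\em Galois extensions of a maximal
cyclotomic field}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979), 267--276.

\bibitem[Bu26]{Bu26} F.~Buonerba, {\em Belyi maps with bounded ramification
and universal curves}, arXiv:2612.27302.

\bibitem[ElMc12]{ElMc12} J.~S.~Ellenberg, D.~B.~McReynolds, {\em Arithmetic
Veech sublattices of $\SL(2,\ZZ)$}, Duke Math. J. 161 (2012), 415--429.

\bibitem[GoJa15]{GoJa15} G.~Gonz\'alez-Diez, A.~Jaikin-Zapirain, {\em The
absolute Galois group acts faithfully on regular dessins and on Beauville
surfaces}, Proc. London Math. Soc. 111 (2015), 775--796.

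\bibitem[GuJu00]{GuJu00} E.~Gutkin, C.~Judge, {\em Affine mappings of
translation surfaces: geometry and arithmetic}, Duke Math. J. 103 (2000),
191--213.

\bibitem[HoMo11]{HoMo11} Y.~Hoshi, S.~Mochizuki, {\em On the combinatorial
anabelian geometry of nodally nondegenerate outer representations}, Hiroshima
Math. J. 41 (2011), 275--342.

\bibitem[Ja80]{Ja80} M.~Jarden, {\em Normal automorphisms of free profinite
groups}, J. Algebra 62 (1980), 118--123.

\bibitem[Ku14]{Ku14} R.~A.~Kucharczyk, {\em The Galois action on Hurwitz
curves}, arXiv:1401.6471.

\bibitem[MaTa00]{MaTa00} M.~Matsumoto, A.~Tamagawa, {\em Mapping-class-group
action versus Galois action on profinite fundamental groups}, Amer. J. Math.
122 (2000), 1017--1026.

\bibitem[Mo05]{Mo05} M.~M\"oller, {\em Teichm\"uller curves, Galois actions
and $\widehat{GT}$-relations}, Math. Nachr. 278 (2005), 1061--1077;
arXiv:math/0311308.

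\bibitem[Mo06a]{Mo06a} M.~M\"oller, {\em Variations of Hodge structures of a
Teichm\"uller curve}, J. Amer. Math. Soc. 19 (2006), 327--344.

\bibitem[Mo06b]{Mo06b} M.~M\"oller, {\em Periodic points on Veech surfaces and
the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. 165 (2006),
633--649.

\bibitem[Ni14]{Ni14} F.~Nisbach, {\em The Galois action on M-Origamis and
their Teichm\"uller curves}, arXiv:1408.6769.

\bibitem[Or51]{Or51} O.~Ore, {\em Some remarks on commutators}, Proc. Amer.
Math. Soc. 2 (1951), 307--314.

\bibitem[Sc05]{Sc05} G.~Schmith\"usen, {\em Veech groups of origamis},
Dissertation, Karlsruhe, 2005.

\bibitem[SmWe10]{SmWe10} J.~Smillie, B.~Weiss, {\em Finiteness results for
flat surfaces: large cusps and short geodesics}, Comment. Math. Helv. 85
(2010), 313--336.

\end{thebibliography}

\end{document}
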